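\documentclass[preprint,prl,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}
\title{Thermodynamics and the rigidity of multipartite entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find a family of additive, single-copy entropies that every asymptotically reversible transformation of pure-state entanglement conserves. With them we show that, for three or more parties, generic pure states are reversibly interconvertible {\it only if they are equal up to local unitaries}. We also identify all three-party pure states that can be exchanged reversibly for singlets and GHZ states.
\end{abstract}
\maketitle

How many kinds of entanglement are there? For two parties and pure states there is one. Bennett, Bernstein, Popescu and Schumacher~\cite{BBPS} showed that many copies of any such state can be exchanged reversibly for singlets. Popescu and Rohrlich~\cite{PR} then adapted Carnot's argument to conclude that the entropy of entanglement is the only measure, a result later put in axiomatic form~\cite{DHR}. Here we determine what the thermodynamic argument yields for three or more parties. We show that, for almost all states, passing to many copies makes no two states equivalent that were not already related by local unitaries.

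Thermodynamics needs few variables because reversible processes connect systems that differ microscopically. Bennett, Popescu, Rohrlich, Smolin and Thapliyal~\cite{BPRST} sought the same economy for multipartite entanglement. Having shown that single copies of pure states are interconvertible only when related by local unitaries, they turned to many copies, and asked whether a finite set of states generates all others reversibly. Singlets do not suffice~\cite{LPSW}, nor do singlets and GHZ states together~\cite{AVC}. Recently Gu, Wang and Qiu~\cite{GWQ}, and Douglas and Mghirbi~\cite{DM}, proved that no finite set suffices: $M$ states generate at most $M$ members of a particular one-parameter family of three-qubit states. Thus there are infinitely many kinds of entanglement. These results do not tell us when two states outside such special families are of the same kind.

Let $m\ge3$ parties share copies of finite-dimensional pure states $\psi_1,\dots,\psi_J$, and consider two collections,
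\begin{equation}
\Psi=\bigotimes_j\psi_j^{\otimes n_j},\qquad \Phi=\bigotimes_j\psi_j^{\otimes n'_j},
\label{coll}
\end{equation}
with $n_j=r_jN+o(N)$ and $n'_j=r'_jN+o(N)$. We say that the rates $r$ can be {\it converted} to the rates $r'$ if, along some sequence $N\to\infty$, local operations and classical communication take $\Psi$ to a state whose fidelity with $\Phi$ is at least $e^{-o(N)}$. The conversion is {\it reversible} if $r'$ can also be converted to $r$. This is far less than the usual demand that the fidelity tend to 1, so it strengthens any proof of impossibility. The definition allows $o(N)$ qubits of quantum communication, since singlets may be included at rate zero. The only property of the operations that we use is that their Kraus operators are products over the parties.

Our conserved quantities come from two mathematical moves, which the parties need not be able to perform. Call the tensor factors of a pure state $\chi$ its {\it legs}, and let $\rho_A$ be its density matrix on a set $A$ of legs. The moves are
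\begin{equation}
\hbox{reflection:}\quad\chi\mapsto|\rho_A^{1/2}\rangle,\qquad\qquad
\hbox{flow:}\quad\chi\mapsto\rho_A^{it}\,\chi .
\end{equation}
Here $t$ is real, powers are taken on the support, and $|\rho_A^{1/2}\rangle$ is the operator $\rho_A^{1/2}$ read as a state of the legs in $A$ and a mirror copy of each. Both moves are familiar in other settings~\cite{moves}. They commute with isometries on individual legs, which we therefore ignore. Fix any finite sequence of moves, apply it to $\psi$, and let $E(\psi)$ be the von Neumann entropy of a fixed set of legs of the result. We call $E$ a {\it derived entropy}. It is computed from one copy without optimization, and it is additive, because the moves respect tensor products.

Our first result is a conservation law. {\it If a conversion is reversible, or merely conserves the entropy rate of each single party, then}
\begin{equation}
\sum_jr_jE(\psi_j)=\sum_jr'_jE(\psi_j)\qquad\hbox{\it for every derived entropy }E.
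\label{law}
\end{equation}

To prove it, we first replace the protocol by a single product operator, using a truncation of singular values like that of Ref.~\cite{GWQ}. Let $s_P$ and $s'_P$ be the entropy rates of party $P$ in $\Psi$ and $\Phi$, in natural units, and fix $\delta>0$. Hoeffding's inequality gives a constant $c>0$ with two properties, for large $N$. There are local projectors $\Pi_P$ of rank at most $e^{N(s_P+\delta)}$ with $\|\Psi-\bigotimes_P\Pi_P\Psi\|\le e^{-cN}$. And every projector $\Theta$ of party $P$ with rank at most $e^{N(s'_P-\delta)}$ has $\|\Theta\Phi\|\le e^{-cN}$.

Let $K^x=\bigotimes_PK^x_P$ be the Kraus operators, so that the fidelity is $F=\sum_x|\langle\Phi|K^x|\Psi\rangle|^2$. Remove the $\lfloor e^{N(s'_P-\delta)}\rfloor$ largest singular values of $K_P^x\Pi_P$, and call the result $B^x_P=(1-\Theta^x_P)K^x_P\Pi_P$. Since $\sum_xK^{x\dagger}K^x\le1$, the two properties show that replacing $K^x$ by $B^x=\bigotimes_PB_P^x$ changes the vector of amplitudes $\langle\Phi|K^x|\Psi\rangle$ by at most $(m+1)e^{-cN}$ in Euclidean norm. Hence $\sum_x|\langle\Phi|B^x|\Psi\rangle|^2\ge F/2$ for large $N$. If some $s'_P$ exceeded $s_P$, every $B^x$ would vanish for small $\delta$. So reversibility implies $s'_P=s_P$ for all $P$, which we now assume. The operator norm obeys $\|B^x_P\|^2\le e^{-N(s_P-\delta)}\|K^x_P\Pi_P\|_2^2$, and therefore
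\begin{equation}
\sum_x\|B^x\|^2\le\prod_Pe^{-N(s_P-\delta)}\Tr\Pi_P\le e^{2m\delta N}.
\end{equation}
For some $x$, then, $|\langle\Phi|B^x|\Psi\rangle|^2/\|B^x\|^2\ge\frac12Fe^{-2m\delta N}$. Letting $\delta$ tend slowly to zero, we obtain operators $C_\ell$ of norm at most 1, one for each leg, with
\begin{equation}
\Bigl|\langle\Phi|\bigotimes_\ell C_\ell\,|\Psi\rangle\Bigr|\ge e^{-o(N)} .
\label{match}
\end{equation}

Property (\ref{match}) survives both moves. To state this precisely, call a list of states $\chi_j$ with a common set of legs {\it matched} if Eq.~(\ref{match}) holds for some contractions $C_\ell$, when $\Psi$ and $\Phi$ are built as in Eq.~(\ref{coll}) from states $\chi_{j,N}$ that tend to $\chi_j$. Take a matched list and a set $A$ of legs. Let $\rho$ and $\sigma$ be the density matrices of $\Psi$ and $\Phi$ on $A$, and let $C=\bigotimes_{\ell\in A}C_\ell$. The Schmidt decomposition gives a contraction $C'$ such that
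\begin{equation}
w(z)\equiv\langle\Phi|\sigma^{-z}\Bigl(\bigotimes_\ell C_\ell\Bigr)\rho^{z}|\Psi\rangle=\Tr\bigl(\sigma^{1/2-z}C\rho^{1/2+z}C'\bigr),
\end{equation}
and $|w(0)|\ge e^{-o(N)}$. We apply H\"older's inequality for Schatten norms in three ways.

First, $|w(0)|\le\|\sigma^{1/4}\|_4\|\sigma^{1/4}C\rho^{1/4}\|_2\|\rho^{1/4}\|_4$. The outer factors equal 1, so
\begin{equation}
|w(0)|^2\le\Tr\bigl(\sigma^{1/2}C\rho^{1/2}C^\dagger\bigr)=\langle\sigma^{1/2}|C\otimes\bar C|\rho^{1/2}\rangle .
\end{equation}
Reflection is continuous, so the reflected list is matched.

Second, $|w(z)|\le1$ throughout the strip $|{\rm Re}\,z|\le\frac12$. Take $t\ne0$, and slit the strip along a short segment $I$ of the imaginary axis around $it$. The two-constants theorem~\cite{Ransford} gives $|w(0)|\le(\max_I|w|)^\gamma$, where $\gamma>0$ is the harmonic measure of the slit seen from 0. As $\gamma$ does not depend on $N$, we have $\max_I|w|\ge e^{-o(N)}$. Shrinking $I$ slowly, we find times $t_N\to t$ with $|w(it_N)|\ge e^{-o(N)}$. But $w(it_N)$ is the amplitude (\ref{match}) after a flow for time $t_N$. The flow replaces each Schmidt coefficient $s$ by $s^{1+2it}$, so it is jointly continuous in the state and the time. Thus the list is still matched after a flow for time $t$.

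Third, using the exponents $2/(1\pm2u)$ with $0<|u|<\frac12$, we get
\begin{equation}
\ln|w(0)|\le u\,\bigl[S_{1/(1+2u)}(\rho)-S_{1/(1-2u)}(\sigma)\bigr],
\end{equation}
where $S_\alpha$ is the R\'enyi entropy. Divide by $N$, let $N\to\infty$, and then let $u\to0$ from either side. We find that in a matched list the entropy of $A$ has the same rate in $\Psi$ as in $\Phi$. This proves Eq.~(\ref{law}).

One reflection already settles a question about three parties. Reflect in parties 1 and 2, and take the entropy of leg 1 together with its mirror copy. Subtracting the mutual information of 1 and 2 gives the {\it Markov gap}, which we now know to be conserved. Zou, Siva, Soejima, Mong and Zaletel~\cite{Zou} proved that it vanishes if and only if the state is a sum of triangles,
\begin{equation}
\psi=\sum_k\sqrt{p_k}\;|\alpha_k\rangle_{12}\,|\beta_k\rangle_{23}\,|\gamma_k\rangle_{31},
\label{sots}
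\end{equation}
where each factor is a bipartite state and different terms have orthogonal supports for every party. Singlets and GHZ states are of this form. Conversely, each state (\ref{sots}) can be exchanged reversibly for them~\cite{converse}. Hence {\it a three-party pure state can be exchanged reversibly for singlets and GHZ states if and only if it is a sum of triangles}. Borrowing further singlets and GHZ states makes no difference.

We turn to our main result. Suppose that each party $P$ has dimension at least 2 and an invertible density matrix $\rho_P$. We work in its eigenbasis, with eigenvalues $\lambda^P_a$ in decreasing order, and write $\omega^P_{aa'}=\ln(\lambda^P_a/\lambda^P_{a'})$. Give the observables of $P$ the inner product $(x,y)=\Tr(\rho_P^{1/2}x\rho_P^{1/2}y)$, and let $V_P$ be the space of those with mean zero. Define
\begin{equation}
T_{QP}\,x=\rho_Q^{-1/2}\,\Tr_P(x\rho_{PQ})\,\rho_Q^{-1/2},\qquad \Delta_tx=\rho_P^{it}x\rho_P^{-it},\qquad W=T_{12}T_{21}.
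\end{equation}
The map $T_{QP}$ is positive and unital, takes $V_P$ into $V_Q$, and has adjoint $T_{PQ}$. Let $\nu$ be the largest eigenvalue of $W$ on $V_1$, with unit eigenvector $v$. (The number $\sqrt\nu$ is a quantum maximal correlation~\cite{maxcor}.) We call the state {\it generic} if three conditions hold:
\begin{itemize}
\item[(i)] The frequencies $\omega^P_{aa'}$, for all $P$ and all ordered pairs $a\ne a'$, are distinct.
\item[(ii)] The eigenvalue $\nu$ is simple, $0<\nu<1$, and $v$ and $T_{21}v$ are not both diagonal.
\item[(iii)] For all $P\ne Q$, $a\ne a'$ and $b\ne b'$,
\[
\langle ab|\rho_{PQ}|a'b'\rangle\ne0,\qquad
\langle ab|\rho_{PQ}|a'b\rangle/\lambda^Q_b\ne\langle ab'|\rho_{PQ}|a'b'\rangle/\lambda^Q_{b'} .
\]
\end{itemize}
We check below that, for every $m\ge3$ and $d\ge2$, all states of $m$ systems of dimension $d$ are generic apart from a set of measure zero. By a {\it cat state} we mean a singlet or a GHZ state shared by any subset of the parties.

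The result is the following. {\it Let $\psi_j$ be finitely many generic states, no two related by local unitaries. If real coefficients $c_j$ and $c'_k$ satisfy}
\begin{equation}
\sum_jc_jE(\psi_j)=\sum_kc'_kE({\rm cat}_k)
\label{rel}
\end{equation}
{\it for every derived entropy $E$, then every $c_j$ is zero. Consequently, in a reversible conversion among generic states and cat states, each generic state has the same rate at the end as at the beginning.}

The second sentence follows from the first and Eq.~(\ref{law}). To prove the first, we drop the terms with $c_j=0$ and suppose that some remain. We shall build long chains out of copies of each state, and find two states whose chains transmit correlations in the same way. A side branch of the chain will then serve as a measuring device, and its readings will show that the two states are equal.

The chains are made from {\it trees}. A tree has $\psi$ and its complex conjugate $\bar\psi$ at alternate vertices. An edge of type $P$ and time $t$ joins the legs $P$ of two vertices, and contracts their common index $a$ with weight $(\lambda_a^P)^{-1/2+it}$. The uncontracted legs are the leaves. Attaching a vertex to a leg applies an isometry to that leg, so a tree, seen from any vertex, is $\psi$ or $\bar\psi$ with an isometry on each leg. Every tree can be made by our moves. To add a vertex at a leaf, reflect in all the other leaves. This joins the tree to its mirror image by an edge of time zero, and a flow on the old leaves sets the time. The branches hanging from the new vertex are isometries on its legs, and we count each of them as one leg.

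Let us write observables on the legs of $\bar\psi$ in transposed form. Pulling an observable back through these isometries then applies $T_{QP}$ at each vertex entered by leg $P$ and left by leg $Q$, and $\Delta_{\pm t}$ at each edge. We say that the observable is {\it carried} along the path. Carrying in the opposite direction is the adjoint map. If $x$ and $y$ are observables on two leaves, the mean of $x\otimes y$ is the inner product of $x$ with $y$ carried to the leaf of $x$. In particular, a {\it stretch} of $2L$ vertices, with types $1,2,1,\dots,1$ and zero times, acts on $V_1$ as
\begin{equation}
W^L=\nu^L\bigl[\,v\,(v,\cdot)+o(1)\bigr].
\label{stretch}
\end{equation}

Next we define a {\it block}. Take a tree with two chosen leaves of type 1, the input and the output, joined by a path that starts with $\psi$ and has an even number of vertices. Fix an edge of this path, and let $Y$ be the set of leaves on the output side of it. Then apply any sequence of flows on sets $Y$, $Z$ or $Y\cup Z$, where each $Z$ is a leaf outside $Y$ other than the input. None of these flows changes the density matrix of $Y$. We can therefore put blocks in series: join their trees, and perform the flows block by block from the input end, with $Y$ enlarged to include everything beyond. Earlier flows do not alter the density matrices that define later ones, and whatever is attached to an output is an isometry on it. So each block acts just as it does alone. It carries observables from output to input by a linear map $G$ that preserves $V_1$. We write $f(G)=(v,Gv)$, and $f_j(G)$ for its value when the same block is built from $\psi_j$.

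Put $k\ge0$ blocks in series, with a stretch before and after each. The chain carries observables by $W^LG_1W^L\cdots G_kW^L$. By Eq.~(\ref{stretch}), the state of its two end leaves differs from the product of their marginals by $\nu^{(k+1)L}[\prod_if(G_i)\,\xi+o(1)]$, where $\xi\ne0$ depends only on $\psi$. Relative entropy has a positive definite Hessian at an invertible state, so the mutual information of the end leaves is
\begin{equation}
I_j(L)=\nu_j^{2(k+1)L}\Bigl[\kappa_j\prod_{i=1}^kf_j(G_i)^2+o(1)\Bigr],\qquad\kappa_j>0 .
\label{mi}
\end{equation}
This mutual information is a combination of derived entropies. For a cat state $W^2=W$, so the mutual information does not depend on $L\ge1$. By Eq.~(\ref{rel}), $\sum_jc_jI_j(L)$ is then constant, and since it tends to zero, it vanishes. Keep only the states for which $\nu_j$ has its largest value $\nu$. For these, the limit $L\to\infty$ gives
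\begin{equation}
\sum_jc_j\kappa_j\prod_{i=1}^kf_j(G_i)^2=0
\label{char}
\end{equation}
for all $k\ge0$ and all blocks. We now argue as in Dedekind's lemma on characters. If the functions $f_j^2$ were all different, some polynomial in finitely many of their values would equal 1 for one $j$ and 0 for the others. Equation (\ref{char}) would give $c_j\kappa_j=0$, which is false. Hence two of the states, say $\psi$ and $\phi$, have the same $\nu$ and the same $f(G)^2$ for every block. We shall show that they are related by local unitaries, a contradiction.

We need one consequence of genericity. Call an observable {\it full} if its diagonal entries are distinct and none of its other entries vanishes. If $x$ is not diagonal, then $T_{QP}\Delta_tx$ is full for almost every $t$. Indeed,
\begin{equation}
(T_{QP}\Delta_tx)_{bb'}=(\lambda^Q_b\lambda^Q_{b'})^{-1/2}\sum_{a,a'}e^{it\omega^P_{a'a}}\,x_{a'a}\,\langle ab|\rho_{PQ}|a'b'\rangle ,
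\end{equation}
and by (i) and (iii) each off-diagonal entry, and each difference of diagonal entries, has a nonzero Fourier coefficient. Moreover, $T_{12}\Delta_tT_{21}v$ is not diagonal for almost every $t$. If $T_{21}v$ is not diagonal, we have just shown this. Otherwise $v$ is not diagonal, by (ii), and the claim follows by analyticity from the value $\nu v$ at $t=0$. Thus, along any path that begins with the types $1,2,1$, the observable $v$ is full from the third vertex on, for almost all edge times. Since $m\ge3$, such a path can end in any type, with either parity.

Now we build the measuring device. {\it Let $Z_1,\dots,Z_k$ be leaves of a tree $\Gamma$, such that some leaf is not among them and some type $R$ is not among their types. Then the distribution $p(b_1,\dots,b_k)$ of outcomes, when these leaves are measured in their eigenbases, is the same for $\psi$ as for $\phi$.}

To see this, take a block whose path leaves a certain vertex, the junction, by an edge of type $R$ and time $s$. This edge defines $Y$, which we identify with leg $R$ of the junction. From a third leg of the junction run a side path, containing a stretch of $2L$ vertices, to the unused leaf of $\Gamma$. Four kinds of observable arise by carrying $v$. Let $x$ come from the input to leg $R$ of the junction, and $y$ from the output to the far end of the edge. Let $h$ come from the near end of the stretch to leg $R$ of the junction, and $g^i$ from the far end of the stretch to $Z_i$. By the preceding paragraph we can choose the connecting paths so that all of these are full, for both states and almost all edge times. Fix such times, leaving $s$ free, and denote the diagonal entries of $h$ and $g^i$ by $h_a$ and $g^i_b$.

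Put $\epsilon=\nu^L$, and let $Z$ stand for all the $Z_i$ together. Equation (\ref{stretch}) gives $\rho_{YZ}=\rho_Y\otimes\rho_Z+O(\epsilon)$ and
\begin{equation}
\langle ab|\rho_{YZ_i}|ab\rangle=\lambda^Y_a\lambda^{Z_i}_b\bigl[1+\epsilon h_ag^i_b+o(\epsilon)\bigr].
\label{diag}
\end{equation}
The types of $Y$ and $Z_i$ differ, so by (i) the spectrum of $\rho_Y\otimes\rho_{Z_i}$ is simple. Hence the eigenvalues of $\rho_{YZ_i}$ are also given by Eq.~(\ref{diag}), and its eigenvectors are $|ab\rangle+O(\epsilon)$. Apply the flow on $Y\cup Z_i$ for time $\tau_i/\epsilon$, and then the flows on $Y$ and on $Z_i$ for time $-\tau_i/\epsilon$. These times are the same for $\psi$ and $\phi$. The three flows make a gate within $O(\epsilon)$ of a diagonal unitary, and as $L\to\infty$ the gate tends to
\begin{equation}
|ab\rangle\mapsto e^{i\tau_ih_ag^i_b}\,|ab\rangle .
\label{gate}
\end{equation}

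We apply these gates for $i=1,\dots,k$ in turn, and must check that the earlier ones do not spoil the later ones. The product of the first $i-1$ gates has the form $De^{iH}$, with $D$ diagonal and $H=O(\epsilon)$, and it does not act on $Z_i$. Since $\rho_Y$ is diagonal, the state of $YZ_i$ remains $\rho_Y\otimes\rho_{Z_i}+O(\epsilon)$. In the Heisenberg picture the projector $\pi_a=|a\rangle\langle a|_Y$ becomes $\pi_a+i[\pi_a,H]+O(\epsilon^2)$. The commutator, multiplied by $|b\rangle\langle b|_{Z_i}$, has mean zero in $\rho_Y\otimes\rho_Z$, because that state commutes with $\pi_a$. So the entries (\ref{diag}) change only by $O(\epsilon^2)$, and Eq.~(\ref{gate}) holds for every $i$.

As $L\to\infty$, the leaves $Z$ become independent of the input and $Y$ before the gates act. Thus, up to signs of $s$ and $\tau$ that are the same for both states,
\begin{equation}
f(G)\to\sum_{a,a'}\sqrt{\lambda^R_a\lambda^R_{a'}}\;x_{a'a}\,y_{aa'}\,e^{is\omega^R_{aa'}}\;\hat p\bigl((h_{a'}-h_a)\tau\bigr),\qquad
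\hat p(\tau)=\sum_bp(b)\,e^{i\sum_l\tau_lg^l_{b_l}} .
\end{equation}
The squares of these limits agree for $\psi$ and $\phi$. The highest frequency in $s$ comes from the largest and smallest eigenvalues of $\rho_R$ alone. In the square, its coefficient is a nonzero constant times $\hat p(\theta\tau)^2$, with $\theta\ne0$. Setting $\tau=0$ shows that this frequency and this constant agree for the two states. Then $\hat p(\theta\tau)^2$ agrees, and so does $\hat p(\theta\tau)$, which is analytic and equals 1 at the origin. The random vector with components $\theta g^i_{b_i}$ therefore has the same distribution for both states. Its $i$th component takes distinct values with the distinct probabilities $\lambda^{Z_i}_b$. So the spectra agree, each value corresponds to the same label $b$ in both states, and $p$ agrees. By continuity this holds for all edge times of $\Gamma$, as claimed.

Three small trees now determine the state. A single vertex shows that $\psi$ and $\phi$ have the same local spectra. Next, for $Q\ne P$, consider the observable $e^{Qb}=T_{PQ}|b\rangle\langle b|$ of party $P$. Join two vertices by an edge of type $P$, and measure leaf $Q$ of one and leaf $Q'$ of the other. The probabilities are $(e^{Qb},\Delta_{\pm t}e^{Q'b'})$. By (i), their Fourier coefficients give all products $\overline{e^{Qb}_{aa'}}\,e^{Q'b'}_{aa'}$ with $a\ne a'$. Hence the entries $e^{Qb}_{aa'}$ for $\phi$ are those for $\psi$ times a phase $\alpha^P_{aa'}$ that is independent of $Q$ and $b$. By (iii), for each $Q$ there is a $b$ with $e^{Qb}_{aa'}\ne0$.

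Finally, choose a string $o=(o_1,\dots,o_m)$ whose amplitude $\psi_o$ is not zero. Let $a$ be any other string, let $A$ be the set of parties with $a_P\ne o_P$, and pick $R\in A$. To each leg $P\in A$ of a central vertex $\psi$ attach one vertex, with time $t_P$, and measure a leaf of it whose type $Q$ is neither $P$ nor $R$. Select an outcome $b$ with $e^{Qb}_{o_Pa_P}\ne0$. Measure the central legs $P\notin A$ directly, and select the outcomes $o_P$. Type $R$ is not measured, and some leaf is unused, so the probability of these outcomes is the same for both states. In it, the coefficient of $\prod_{P\in A}\exp(-it_P\omega^P_{o_Pa_P})$ is $\bar\psi_o\psi_a\prod_{P\in A}e^{Qb}_{o_Pa_P}$. Therefore
\begin{equation}
\bar\psi_o\psi_a=\bar\phi_o\phi_a\prod_{P\in A}\alpha^P_{o_Pa_P}\qquad\hbox{for all }a\ne o .
\end{equation}
We absorb the phases $\alpha$ into the local bases for $\phi$. Summing the squared moduli over all strings with a fixed $a_1\ne o_1$ gives $|\psi_o|^2\lambda^1_{a_1}=|\phi_o|^2\lambda^1_{a_1}$. After an overall change of phase, $\phi_o=\psi_o$, and then $\phi=\psi$. This is the contradiction we sought.

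It remains to check that almost all states of $m$ systems of dimension $d$ are generic. Fix $P\ne Q$. The states with $\rho_P$ or $\rho_Q$ singular form a proper complex subvariety. Elsewhere the maps $\psi\mapsto\rho_P$ and $\psi\mapsto\rho_Q$ are submersions, and Hermitian matrices with a repeated eigenvalue have codimension 3. So the states for which both matrices are invertible form a connected open set of full measure, and so do those for which both are also nondegenerate. On the latter set the eigenvalues and eigenprojectors are real analytic. A real analytic function on a connected open set is either identically zero or nonzero almost everywhere. We thus need just one example for each requirement, and in it all but three parties may be unentangled.

The first example is $\sum_{a,b}\sqrt{p_aq_b}\,|a,b,l(a,b)\rangle$, where $l$ is a Latin square. Here $\rho_P$ and $\rho_Q$ are diagonal with arbitrary spectra $p$ and $q$, which settles (i). Choosing $l$ with $l(a,b)=l(a',b')$ settles the first inequality of (iii).

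The second example is $\sum_b(\rho^{1/2}U|b\rangle)_P|b\rangle_Q|b\rangle$, with $\rho$ diagonal, invertible and nondegenerate, and $U$ unitary. For almost every $U$, no entry of $U$ vanishes, the numbers $\lambda^Q_b=(U^\dagger\rho U)_{bb}$ are distinct, and for $a\ne a'$ the numbers $U_{ab}\bar U_{a'b}/\lambda^Q_b$ are distinct. (For the last point, test a $U$ whose columns $b,b'$ are $(|a\rangle\pm|a'\rangle)/\sqrt2$.) This settles the second inequality of (iii). Also, for diagonal $x$ we have $T_{PQ}x=UxU^\dagger$, which is diagonal only if $x$ is a multiple of the identity. Taking $(P,Q)=(2,1)$, we see that for almost all states $T_{21}$ sends no nonzero diagonal element of $V_1$ to a diagonal matrix. This gives the last part of (ii).

For the rest of (ii) it suffices that $W$ have simple spectrum on the space of all observables, since a positive unital map has spectral radius 1. The discriminant of $W$ is analytic wherever $\rho_1$ and $\rho_2$ are invertible. Let $X_1$ be diagonal with positive entries $k_a$ whose products $k_ak_b$, $a\le b$, are distinct. Let every entry of $X_2$ equal a small $\eta>0$, and put $\Lambda(y)=X_1yX_1+X_2yX_2$. The second term annihilates antisymmetric matrices and raises each eigenvalue on symmetric ones at order $\eta^2$, so $\Lambda$ has simple positive spectrum. By the Perron--Frobenius theorem its top eigenvector $\Omega$ may be taken positive semidefinite, and by simplicity it is real. It is invertible, because its support is invariant under both $X_1$ and $X_2$. The state with amplitudes proportional to $(\Omega^{1/2}X_c\Omega^{1/2})_{ab}$, $c=1,2$, has $\rho_1=\rho_2\propto\Omega^2$. In the orthonormal coordinates $y=\rho_1^{1/4}x\rho_1^{1/4}$, its map $T_{21}$ is proportional to $y\mapsto\Lambda(y^T)$. So $W$ has simple spectrum, and the proof is complete.

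We can now say what becomes of the thermodynamic argument. It requires a measure to be additive and to be conserved in reversible conversions. For two parties these requirements leave only a choice of unit~\cite{PR}. For three or more, they place no restriction on the values at inequivalent generic states: by the independence just proved, any values prescribed at finitely many of them are attained by a finite combination of derived entropies. Even a generic state and its complex conjugate, which have equal spectra across every cut, are not reversibly interconvertible unless local unitaries relate them.

It also follows that {\it any $M$ pure states, helped by any number of cat states, reversibly generate at most $M$ inequivalent generic states}. For by Eq.~(\ref{law}) the derived entropies of the generated states lie, modulo those of cat states, in a space of dimension at most $M$. Hence the finite subsets of a countable list generate only a set of measure zero. References~\cite{GWQ,DM} obtain the count $M$ for the family $\sqrt{1-p}\,|\Phi_+\rangle|0\rangle+\sqrt p\,|\Phi_-\rangle|1\rangle$, where $\Phi_\pm=(|00\rangle\pm|11\rangle)/\sqrt2$ and $0<p<\frac12$. We obtain it for almost all states, in every dimension and for any number $m\ge3$ of parties. Their family is not generic, but a chain with no blocks covers it too. Taking its first and last qubits as parties 1 and 2 gives $\nu=2\sqrt{p(1-p)}$, so the functions (\ref{mi}) for different $p$ decay at different rates and are independent.

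Our argument has limits. We have shown that derived entropies are conserved, not that they decrease under irreversible operations. They establish that a conversion is irreversible without saying how much is lost, whereas Refs.~\cite{GWQ,DM} give monotones and quantitative bounds for their examples. Nor have we classified the exceptional states. They include all tensor products and all locally orthogonal sums, and among them there are reversible conversions that local unitaries cannot perform, such as those for the states (\ref{sots}). The conservation law (\ref{law}) holds for all of them. Whether it is also sufficient for reversibility, as it is for two parties and for generic states, we do not know.

\end{document}
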